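\documentclass{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}

\begin{document}
\title{Sharp estimates for many sums and products via valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $k$-fold sum-product exponent of the real numbers, of the complex numbers and of $\F_q((t))$ is asymptotic to $\log k/\log\log k$. We also show that the exponent of the integers is at least $c\log k$, and is therefore strictly larger for large $k$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a finite subset of a field, let $k\ge 2$, and put
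$$ kA=\{a_1+\dots+a_k: a_i\in A\},\qquad A^{(k)}=\{a_1\cdots a_k: a_i\in A\}.$$
For $A=\{1,\dots,n\}$ we have $|kA|\le kn$ and $|A^{(k)}|=n^{k-o(1)}$. For $A=\{2,4,\dots,2^n\}$ we have $|A^{(k)}|\le kn$ and $|kA|\ge\binom nk$. The many sums and products problem asks how small the two sets can be at the same time. For an infinite subring $R$ of a field, the answer is recorded by the exponent
$$ b_R(k)=\liminf_{A\subset R,\ |A|\to\infty}\frac{\log\max\{|kA|,|A^{(k)}|\}}{\log|A|}.$$

Erd\H os and Szemer\'edi \cite{ES} conjectured that $b_\Z(k)=k$. Bourgain and Chang \cite{BC04}, building on \cite{Ch}, proved that $b_\Z(k)\to\infty$, and treated algebraic numbers of bounded degree in \cite{BC09}. The best bound for the integers known to us is that of P\'alv\"olgyi and Zhelezov \cite{PZ},
$$ b_\Z(k)\ge c\,\frac{\log k}{\log\log k}.$$

For the real numbers, a lower bound follows from work of Mudgal \cite{Mu} and the theorem of Gowers, Green, Manners and Tao \cite{GGMT}. An upper bound was found by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, who disproved the real form of the conjecture. Together these give
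$$ (\log k)^{c}\le b_\R(k)\le C\,\frac{\log k}{\log\log k}.$$
It is suggested in \cite{BSSZ} that the upper bound has the correct order, and that better estimates for linear equations in multiplicative groups would show this.

In finite fields, growth was established by Bourgain, Katz and Tao \cite{BKT}. Hart, Iosevich and Solymosi \cite{HIS} obtained explicit exponents from Kloosterman sums, including one for triple products. They left open the treatment of longer products, and that question is our starting point. Here we study it in fields that carry non-trivial absolute values. We determine $b_R(k)$ asymptotically for $\R$, $\C$ and $\F_q((t))$, and we show that the integers have a larger exponent.

We now state the results. Throughout, $c$ and $C$ are positive absolute constants, logarithms are natural, and the numbers $a$ and $m$ are defined by
$$ |kA|=k^{a},\qquad |A^{(k)}|=k^{m}.$$

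\begin{theorem}\label{main}
Let $k$ be sufficiently large, and let $A$ be a finite subset of a field of characteristic zero with $|A|\ge2$. Then
\begin{equation}\label{maineq}
\log|A|\le m\left(\log\log k+C(\log\log k)^{2/3}\right)+Ca.
\end{equation}
In particular,
$$ \max\{|kA|,|A^{(k)}|\}\ge|A|^{(1-o(1))\frac{\log k}{\log\log k}},$$
where $o(1)$ tends to zero as $k\to\infty$, uniformly in $A$.
\end{theorem}

For large sets of integers the factor $\log\log k$ can be removed.

\begin{theorem}\label{integers}
Let $k$ be sufficiently large, and let $A\subset\Z$ be finite with $|A|\ge2$. Then
$$ \log|A|\le C(a+m+\sqrt k).$$
In particular, if $|A|\ge 2^k$, then
$$ \max\{|kA|,|A^{(k)}|\}\ge|A|^{c\log k}.$$
\end{theorem}

In positive characteristic, the bound of Theorem \ref{main} can fail only because of finite subfields.

\begin{theorem}\label{charp}
Let $k$ be sufficiently large, and let $A$ be a finite subset of a field $F$ of positive characteristic with $|A|\ge2$. Suppose that $|A\cap xF_0^*|\le M$ for every finite subfield $F_0\subset F$ and every $x\in F^*$. Then
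$$ \log|A|\le m\left(\log\log k+C(\log\log k)^{2/3}\right)+a+\log 2M.$$
\end{theorem}

Matching examples give the following conclusion.

\begin{corollary}\label{exponent}
Let $R$ be $\R$, $\C$, or $\F_q((t))$ with $q$ fixed. Then, as $k\to\infty$,
$$ b_R(k)=(1+o(1))\frac{\log k}{\log\log k},\qquad\text{whereas}\qquad b_\Z(k)\ge c\log k.$$
\end{corollary}

Thus $b_\Z(k)>b_\R(k)$ for all large $k$. As far as we know, the sum-product exponents of the integers and the reals had not previously been shown to differ for any $k$.

Two problems remain open. Theorem \ref{integers} is still far from the conjectured value $b_\Z(k)=k$. Also, Theorem \ref{charp} is empty when $F$ itself is finite, and Theorem \ref{main} transfers to $\F_p$ only when $p$ is large in terms of $k$ and $|A|$. So we do not settle the question of \cite{HIS} for sets of size $q^{\delta}$ in $\F_q$.

The method also yields a sharp bound for additive relations in multiplicative groups. Let $E_s(A)$ be the number of solutions of
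$$ x_1+\dots+x_s=y_1+\dots+y_s,\qquad x_i,y_i\in A.$$
The \emph{rank} of an abelian group $\Gamma$ is the dimension of $\Gamma\otimes\Q$.

\begin{theorem}\label{energy}
Let $F$ be a field of characteristic zero, let $\Gamma\subset F^*$ be a subgroup of rank $r$, and let $A\subset\Gamma$ be finite. Then for every $s\ge2$,
$$ E_s(A)\le s^{Cs(r+1)}|A|^s.$$
\end{theorem}

For rational numbers with prime factors in a fixed set of $r$ primes, this is due to Chang \cite{Ch}. In general, the bounds of Amoroso and Viada \cite{AV} for unit equations give an estimate with $s^4(s+r)$ in place of $s(r+1)$. We shall see that the exponent $s(r+1)$ is optimal up to the constant. None of our proofs uses the subspace theorem.

There are two main tools. The first bounds the rank of a set with few $k$-fold sums. With an unspecified constant in place of $1+30\epsilon$, it is a consequence of the weak polynomial Freiman--Ruzsa theorem \cite{GMT,GGMT}. We need the constant to tend to $1$.

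\begin{theorem}\label{rank}
Let $0<\epsilon\le1/100$ and $k\ge4^{1/\epsilon}$. Let $A$ be a finite non-empty subset of an abelian group with $|kA|\le k^r$. Then $A$ can be covered by at most $\exp(4r/\epsilon^2)$ cosets of a finitely generated subgroup of rank at most $(1+30\epsilon)r$.
\end{theorem}

The second tool separates a set according to absolute values. By an \emph{absolute value} on a field $F$ we mean either a real-valued non-archimedean absolute value, or a function $x\mapsto|\sigma x|$ with $\sigma:F\to\C$ an embedding. The \emph{level} of $x\in F^*$ is $\log|x|$ in the first case and $\lfloor\log|\sigma x|\rfloor$ in the second. A list of absolute values divides $F^*$ into \emph{classes}, on each of which all the levels are constant. Put
$$ N_s(S)=E_s(S)^{1/s},\qquad L_s=2s(2+\log 2s).$$

\begin{theorem}\label{decoupling}
Let $s\ge2$, fix a list of $n$ absolute values on a field $F$, and let $S\subset F^*$ be finite and non-empty. Then
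\begin{equation}\label{dec1}
N_s(S)\le L_s^n\sum_{P}N_s(S\cap P),
\end{equation}
where $P$ runs over the classes. If $|S\cap P|\le M$ for every $P$, then
\begin{equation}\label{dec2}
|S|\le L_s^n\,M\,|sS|^{1/s}.
\end{equation}
\end{theorem}

This idea goes back to Chang \cite{Ch}, who used $p$-adic absolute values and lost a factor of order $s^2$ for each of them. The constant in Corollary \ref{exponent} depends on losing only $s^{1+o(1)}$, and on allowing archimedean absolute values.

The one deep input is the entropy form of Marton's conjecture \cite[Theorem 1.8]{GGMT}. Write $\Ent$ for Shannon entropy. For finitely supported random variables $X,Y$ in an abelian group, with independent copies $X',Y'$, put
$$ d[X;Y]=\Ent(X'+Y')-\tfrac12\Ent(X)-\tfrac12\Ent(Y)\ge0.$$
In characteristic two this is the usual entropic Ruzsa distance.

\begin{theorem}[Gowers, Green, Manners and Tao]\label{pfr}
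Let $Y_1,Y_2$ be random variables in $\F_2^n$. There is a subspace $V$ such that, with $U_V$ uniform on $V$,
$$ d[Y_1;U_V]+d[Y_2;U_V]\le11\,d[Y_1;Y_2].$$
\end{theorem}

\section{Proof of Theorem \ref{main}}

Let $K$ be a number field. We write $\E$ for the average over all embeddings $\sigma:K\to\C$, and $\|\cdot\|$ for the corresponding $L^2$ norm. For $x\in K^*$ put $\lambda_x(\sigma)=\log|\sigma x|$. Call a set $S$ of units of the ring of integers of $K$ \emph{$\delta$-small} if $\|\lambda_x\|\le\delta$ for every $x\in S$. The norm of a non-zero algebraic integer is a non-zero integer, so
\begin{equation}\label{norm}
\E\log|\sigma x-\sigma y|\ge0\qquad\text{for distinct }x,y\in S.
\end{equation}

We need two lemmas, whose proofs are given at the end of the section.

\begin{lemma}\label{places}
Let $F$ be a finitely generated field of characteristic zero, and let $\Gamma\subset F^*$ be a finitely generated subgroup of rank $r$. There are a number field $K\subset F$ and a list of at most $r$ absolute values on $F$ with the following property. For $0<\delta\le1$, any finite set lying in one coset of $\Gamma$ and in one class can be partitioned into at most $2(10/\delta)^r$ sets of the form $x_0S$, where $x_0\in F^*$ and $S\subset K$ is $\delta$-small.
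\end{lemma}

\begin{lemma}\label{packing}
If a finite $\frac1{10}$-small set $S\subset K$ lies in a $\Q$-subspace of dimension $D\ge1$, then $|S|\le e^{11D}$.
\end{lemma}

We may assume that the ambient field is $F=\Q(A)$. Note that $a\ge1$, since $|kA|\ge k+1$. Put $\epsilon=(\log\log k)^{-1/3}$.

Apply Theorem \ref{rank} to $A\setminus\{0\}$ in the multiplicative group with parameter $\epsilon$, and to $A$ in the additive group with parameter $1/100$. By the pigeonhole principle there is a non-empty $A'\subset A\setminus\{0\}$ with
\begin{equation}\label{subset}
\log|A'|\ge\log|A|-4m/\epsilon^2-Ca
\end{equation}
that lies in one coset of each of the two resulting groups. Thus $A'$ lies in a coset of a finitely generated group $\Gamma\subset F^*$ of rank $r\le(1+30\epsilon)m$. It also lies in a $\Q$-subspace $W\subset F$ of dimension at most $1.3a+1\le3a$.

Take the absolute values given by Lemma \ref{places} for $\Gamma$. The part of $A'$ in any one class splits into at most $2\cdot100^r$ sets $x_0S$, with $S$ a $\frac1{10}$-small set. Each such $S$ lies in the $\Q$-space $x_0^{-1}W\cap K$. By Lemma \ref{packing}, every class contains at most
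$$ M=2\cdot100^r e^{33a}$$
elements of $A'$.

Now use \eqref{dec2} with $s=\lceil\log k\rceil$. Since $s\le k$, we have $|sA'|^{1/s}\le k^{a/s}\le e^a$. Also $\log L_s\le\log\log k+C\log\log\log k$. Hence
$$ \log|A'|\le(1+30\epsilon)\,m\,(\log\log k+C\log\log\log k)+Ca.$$
Together with \eqref{subset} and the choice of $\epsilon$, this gives \eqref{maineq}. The second assertion follows on bounding $a$ and $m$ by their maximum. Theorem \ref{main} is proved.

\subsection{Proof of Lemma \ref{places}}

Each non-archimedean absolute value on $F$ gives a homomorphism $x\mapsto\log|x|$ from $\Gamma$ to $\R$. Choose $n_0$ of these that form a basis of the real span of all of them, and let $\Gamma_0$ be their common kernel. Then $\Gamma_0$ has rank at most $r-n_0$, and every non-archimedean absolute value equals $1$ on $\Gamma_0$.

A non-archimedean absolute value on a subfield always extends to $F$. Consequently $\Gamma_0$ contains no transcendental element, and no algebraic element that is not a unit. Being finitely generated, $\Gamma_0$ consists of units of a number field $K\subset F$.

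Let $V$ be the real span of the functions $\lambda_x$, $x\in\Gamma_0$, with the $L^2$ inner product. Its dimension $n$ is at most $r-n_0$. We claim that there are embeddings $\sigma_1,\dots,\sigma_n$ of $K$ such that the set
$$ B=\{f\in V:\ |f(\sigma_i)|\le1\ \text{ for }1\le i\le n\}$$
contains at most $2(10/\delta)^n$ points at mutual distances greater than $\delta$.

We may assume that $n\ge1$. The embeddings are chosen greedily, as in the Dvoretzky--Rogers lemma \cite{DR}. Define $w_\sigma\in V$ by $\langle f,w_\sigma\rangle=f(\sigma)$, and put
$$ \rho_\sigma=\max\{\|w_\sigma\|,\sqrt n\},\qquad u_\sigma=w_\sigma/\rho_\sigma.$$
If $\Pi$ is the orthogonal projection onto a subspace of $V$ of dimension $j$, then expanding in an orthonormal basis gives $\E\|\Pi w_\sigma\|^2=j$. In particular $\E\rho_\sigma^2\le2n$, and so some $\sigma$ satisfies $\|\Pi u_\sigma\|^2\ge j/2n$. Choose $\sigma_i$ in this way, with $\Pi$ the projection onto the orthogonal complement of $u_{\sigma_1},\dots,u_{\sigma_{i-1}}$. The map $U:V\to\R^n$ given by $Uf=(\langle f,u_{\sigma_i}\rangle)_{i}$ then satisfies
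$$ |\det U|^2\ge\frac{n!}{(2n)^n}\ge(2e)^{-n}.$$

For $f\in B$, each coordinate of $Uf$ is at most $n^{-1/2}$ in modulus, so the Euclidean norm $|Uf|$ is at most $1$. If $g$ is uniform in the ball of radius $\delta/2$ in $V$, then the mean of $|Ug|^2$ is at most $\delta^2/4$, because $\|u_{\sigma_i}\|\le1$. Hence $|Ug|\le1$ on at least half of this ball.

Now take $T$ points of $B$ at mutual distances greater than $\delta$. The balls of radius $\delta/2$ about them are disjoint, and at least half of each lies in $\{f:|Uf|\le2\}$. Comparing volumes, we obtain
$$ \tfrac12T(\delta/2)^n\le2^n(2e)^{n/2}.$$
Since $4\sqrt{2e}<10$, the claim follows.

Extend each $\sigma_i$ to an embedding of $F$ into $\C$, and add the resulting $n$ absolute values to the $n_0$ already chosen. Let $X$ be a finite set in one coset of $\Gamma$ and one class, and fix $x_1\in X$. For $x\in X$ we have $x/x_1\in\Gamma_0$ and $\lambda_{x/x_1}\in B$. Choose a maximal subset of $X$ for which these functions are more than $\delta$ apart. It has at most $2(10/\delta)^n$ elements, and it contains, for each $x\in X$, an element $x_0$ with $\|\lambda_{x/x_0}\|\le\delta$. Grouping the elements of $X$ by $x_0$ gives the required partition.

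\subsection{Proof of Lemma \ref{packing}}

We use Dudley's sampling argument \cite{Du}. Assume that $|S|\ge2$. Let $x,y\in S$ be distinct, and let $\theta$ be the proportion of $\sigma$ for which $|\sigma x-\sigma y|<1/8$. For every $\sigma$ we have
$$ \log|\sigma x-\sigma y|\le\log2+|\lambda_x(\sigma)|+|\lambda_y(\sigma)|.$$
So \eqref{norm} gives $0\le-\theta\log8+(1-\theta)\log2+1/5$, whence $\theta<1/3$.

By Chebyshev's inequality, $|\sigma x|>e$ for at most one percent of the embeddings, and likewise for $y$. Therefore, for at least half of all $\sigma$, the points $\sigma x$ and $\sigma y$ lie in the disc $|z|<3$ and are at least $1/8$ apart. They are then strictly separated by one of the $194$ lines
$$ \operatorname{Re}z=j/16,\qquad \operatorname{Im}z=j/16,\qquad j\in\Z,\ |j|\le48.$$

Choose $t=\lceil2\log_2|S|\rceil\le5\log|S|$ embeddings independently at random. Since $\binom{|S|}{2}2^{-t}<1$, there is a choice for which every pair in $S$ is separated in this way by one of the chosen embeddings.

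If $W$ is the given $\Q$-subspace, then $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$ extend to linear functionals on $W\otimes\R\cong\R^D$. We have thus found at most $194t$ affine hyperplanes in $\R^D$ that strictly separate the points of $S$. After a small translation of the hyperplanes, these points lie in distinct open cells. The number of cells is at most
$$ \sum_{i\le D}\binom{194t}{i}\le\left(\frac{e(D+194t)}{D}\right)^{D}.$$
Hence $u=D^{-1}\log|S|$ satisfies $u\le1+\log(1+970u)$, which forces $u\le11$.

\section{Proof of Theorem \ref{integers}}

The improvement comes from the fact that all but boundedly many primes are large compared with $k$. At such a prime we replace the loss $L_s$ of Theorem \ref{decoupling} by an absolute constant.

Put $\eta=1/\log k\le1/7$ and $\alpha=\frac12-\eta$. For a finite non-empty $S\subset\Z$ define
$$ \gamma(S)=\inf_{U,V}\frac{|S+U+V|}{(|U||V|)^{\alpha}},$$
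the infimum being over finite non-empty $U,V\subset\Z$. Clearly $\gamma(S)\ge1$, and $\gamma$ is monotone under inclusion.

For $\eta=0$ this is the induced doubling of Matolcsi, Ruzsa, Shakan and Zhelezov \cite{MRSZ}, which was applied to product sets in \cite{PZ}. We use it on the additive side. Taking $\eta>0$ penalizes sets $U,V$ that fill all the residue classes of a large prime.

Let $\ell_0=2^{3+1/(2\eta)}$, so that $\ell_0\le8k^{0.35}$. For a prime $\ell$, put $c_\ell=1/7$ if $\ell\ge\ell_0$, and $c_\ell=\eta$ otherwise.

\begin{lemma}\label{oneprime}
Let $\ell$ be a prime and let $S\subset\Z\setminus\{0\}$ be finite and non-empty. Let $S_e$ be the set of elements of $S$ with $\ell$-adic valuation $e$. Then
$$ \gamma(S)\ge\frac{c_\ell}{2}\sum_{e:\,S_e\ne\emptyset}\gamma(S_e).$$
\end{lemma}

Assuming the lemma for the moment, we finish the proof of the theorem. As before, $a\ge1$. By Theorem \ref{rank} with $\epsilon=1/100$, there is a set $A'\subset A\setminus\{0\}$ with
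$$ \log|A'|\ge\log|A|-Cm-\log2$$
that lies in a coset of a group $\Gamma\subset\Q^*$ of rank at most $1.3m$.

Choose primes whose valuations form a basis for the span of all the valuations restricted to $\Gamma$. There are at most $1.3m$ of them, and their valuations determine an element of $A'$ up to sign. Applying Lemma \ref{oneprime} at each of these primes in turn, we obtain
$$ \gamma(A)\ge\gamma(A')\ge14^{-1.3m}\left(\frac\eta2\right)^{\ell_0}\frac{|A'|}{2}.$$

For an upper bound, note that the product of the ratios $|3^{i+1}A|/|3^iA|$ over $0\le i<\lfloor\log_3k\rfloor$ is at most $k^a$. So there is $j\le k/3$ with $|3jA|\le9^a|jA|$. Taking $U=V=jA$ gives
$$ \gamma(A)\le\frac{|3jA|}{|jA|}\,|jA|^{2\eta}\le9^ae^{2a}.$$
Since $\ell_0\log(2/\eta)\le C\sqrt k$, the two bounds give $\log|A|\le C(a+m+\sqrt k)$. If $|A|\ge2^k$ and $k$ is large, the last term can be absorbed into the left side, and the second assertion follows.

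\subsection{Proof of Lemma \ref{oneprime}}

Suppose that at least two of the sets $S_e$ are non-empty. Let $e$ be the least valuation that occurs, and put
$$ S''=S_e,\qquad S'=S\setminus S_e,\qquad \gamma'=\gamma(S'),\qquad \gamma''=\gamma(S'').$$
We shall prove that
\begin{equation}\label{twopieces}
\gamma(S)\ge\gamma'+c_\ell\min\{\gamma',\gamma''\}.
\end{equation}
This implies $\gamma(S)\ge\gamma'+\frac12c_\ell\gamma''$. Indeed, that is immediate if $\gamma''\le2\gamma'$, and otherwise it follows from $\gamma(S)\ge\gamma''$. The lemma then follows by induction on the number of non-empty $S_e$.

Let $\pi$ be reduction modulo $\ell^{e+1}$. It vanishes on $S'$ and at no point of $S''$. Fix $U$ and $V$, and let $U_x$ and $V_y$ be their fibres under $\pi$. After translating $U$ and $V$, we may assume that $U_0$ and $V_0$ are largest fibres. Put
$$ u(x)=\left(\frac{|U_x|}{|U_0|}\right)^{\alpha},\qquad v(y)=\left(\frac{|V_y|}{|V_0|}\right)^{\alpha},\qquad G(z)=\max_{x+y=z}u(x)v(y).$$
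These functions take values in $[0,1]$ and equal $1$ at $0$. Put also
$$ \Sigma=\sum_zG(z),\qquad \rho=\min\{1,\gamma''/\gamma'\},\qquad T=\max\{\Sigma,1+\rho\}.$$

We bound $|S+U+V|$ in two ways. First, its fibre over $x+y$ contains $S'+U_x+V_y$. Summing over the fibres gives
$$ |S+U+V|\ge\gamma'\,\Sigma\,(|U_0||V_0|)^\alpha.$$
Second, the sets $S'+U_0+V_0$ and $S''+U_0+V_0$ are disjoint, so
$$ |S+U+V|\ge(\gamma'+\gamma'')(|U_0||V_0|)^\alpha.$$
Consequently
$$ \frac{|S+U+V|}{(|U||V|)^\alpha}\ge\gamma'\,\frac{T}{\Psi},\qquad\text{where}\quad \Psi=\Big(\sum_x u(x)^{1/\alpha}\Big)^\alpha\Big(\sum_y v(y)^{1/\alpha}\Big)^\alpha.$$
To prove \eqref{twopieces}, it remains to show that $T/\Psi\ge1+c_\ell\rho$.

Since $u\le G$ and $v\le G$, we have $\Psi\le\Sigma^{2\alpha}\le T^{1-2\eta}$. Thus
$$ T/\Psi\ge T^{2\eta}\ge1+\eta\rho,$$
which settles the case $\ell<\ell_0$. If $\Sigma>2^{1/(2\eta)}$, the same bound gives $T/\Psi\ge2$. We may therefore assume that $\ell\ge\ell_0$ and $\Sigma\le2^{1/(2\eta)}$, so that $8\Sigma\le\ell$.

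For $0<t<1$ let $X_t=\{u^2>t\}$ and $Y_t=\{v^2>t\}$. Both sets contain $0$, and $X_t+Y_t\subset\{G>t\}$. If $t\ge1/16$, then $|X_t|+|Y_t|\le8\Sigma\le\ell$. Every non-trivial subgroup of $\Z/\ell^{e+1}\Z$ has at least $\ell$ elements, so Kneser's theorem \cite[Section 5.1]{TV} gives
$$ |\{G>t\}|-1\ge(|X_t|-1)+(|Y_t|-1)\qquad(1/16\le t<1).$$
The integral of the left side over $(0,1)$ is $\Sigma-1$. For the remaining range of $t$ we have
$$ \int_0^{1/16}(|X_t|-1)\,dt=\sum_{x\ne0}\min\{u(x)^2,\tfrac1{16}\}\le\frac14\sum_{x\ne0}u(x)\le\frac{\Sigma-1}{4},$$
and the same holds for $Y_t$. Adding these estimates gives
$$ \sum_xu(x)^2+\sum_yv(y)^2-2\le\tfrac32(\Sigma-1).$$
As $1/\alpha>2$, it follows that
$$ \Psi\le\Big(\sum_xu(x)^2\Big)^{1/2}\Big(\sum_yv(y)^2\Big)^{1/2}\le1+\tfrac34(T-1).$$
Finally $T\ge1+\rho$, so
$$ \frac T\Psi\ge\frac{1+\rho}{1+\frac34\rho}\ge1+\frac\rho7.$$
This proves \eqref{twopieces} and the lemma.

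\section{Proofs of Theorem \ref{charp} and Corollary \ref{exponent}}

For Theorem \ref{charp}, take $\epsilon=(\log\log k)^{-1/3}$ and $s=\lceil\log k\rceil$ again. Theorem \ref{rank} gives $A'\subset A\setminus\{0\}$, with $|A'|\ge\frac12e^{-4m/\epsilon^2}|A|$, lying in a coset of a finitely generated group $\Gamma$ of rank $r\le(1+30\epsilon)m$.

As in the proof of Lemma \ref{places}, choose at most $r$ non-archimedean absolute values whose common kernel $\Gamma_0\subset\Gamma$ contains no element transcendental over the prime field. Being finitely generated, $\Gamma_0$ lies in a finite subfield. Hence every class contains at most $M$ elements of $A'$. By \eqref{dec2} we have $|A'|\le L_s^rMe^a$, and the theorem follows.

We turn to Corollary \ref{exponent}. The lower bounds follow from Theorems \ref{main}, \ref{integers} and \ref{charp}. In the last of these we may take $M=q-1$, since every finite subfield of $\F_q((t))$ lies in $\F_q$.

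The upper bound for $\R$ and $\C$ comes from the construction in \cite[Lemma 4.2]{BSSZ}, applied to Martinet's towers \cite{Ma}. It states that for every $Y\ge2$ and infinitely many $d$, there is a set $A$ of units in a totally real number field of degree $d$ with
\begin{equation}\label{example}
|A|\ge\frac{(cY)^d}{Y},\qquad \max\{|kA|,|A^{(k)}|\}\le\left(\frac{ke^Y}{c}\right)^d\quad\text{for all }k\ge2.
\end{equation}
Take $Y=\lfloor\log k/\log\log k\rfloor$ and let $d\to\infty$. This gives
$$ b_\C(k)\le b_\R(k)\le\frac{\log k+Y+C}{\log Y-C}=(1+o(1))\frac{\log k}{\log\log k}.$$

For $\F_q((t))$ we use the function field analogue of this construction. By a theorem of Serre \cite{Se}, there are smooth projective curves over $\F_q$ of arbitrarily large genus $g$ with $n\ge c_qg$ rational points $P_1,\dots,P_n$, where $c_q>0$. Completing at $P_1$ embeds the function field of such a curve in $\F_q((t))$.

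By Weil's theorem the class number is at most $(1+\sqrt q)^{2g}$. So the $(Y+1)^n$ divisors $\sum e_iP_i$ with $0\le e_i\le Y$ fall into at most $(nY+1)(1+\sqrt q)^{2g}$ linear equivalence classes. Fix a divisor $D_0$ in a largest class. For every $D$ in that class choose one function with divisor $D-D_0$, and let $A$ be the set of these functions.

The set $kA$ lies in the Riemann--Roch space of $Y\sum P_i$. A product of $k$ elements of $A$ has divisor supported on the $P_i$, with coefficients in $[-kY,kY]$. Therefore
$$ |A|\ge\frac{(Y+1)^n}{(nY+1)(1+\sqrt q)^{2g}},\qquad |kA|\le q^{Yn+1},\qquad |A^{(k)}|\le q(2kY+1)^n.$$
The same choice of $Y$, with $n\to\infty$, gives the required upper bound.

\section{Proof of Theorem \ref{energy}}

Here we have no control of the additive rank, so Lemma \ref{packing} is not available. In its place we use the following lemma, which is a variant of the classical discriminant argument for equidistribution.

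\begin{lemma}\label{sidon}
Let $s\ge2$, $t=10^4s^3$ and $\delta=t^{-2}$. Every finite $\delta$-small set $S$ can be partitioned into at most $2t$ sets $S'$ satisfying $N_s(S')\le s|S'|$.
\end{lemma}

We may assume that $F$ and $\Gamma$ are finitely generated. Take the absolute values of Lemma \ref{places}. Since $N_s$ is invariant under dilation, Lemmas \ref{places} and \ref{sidon} split each set $A\cap P$ into at most $J=4t(10t^2)^r$ sets $S'$ with $N_s(S')\le s|S'|$.

The quantity $N_s^{1/2}$ is an $L^{2s}$ norm; see \eqref{lp} below. The triangle and Cauchy--Schwarz inequalities therefore give $N_s(A\cap P)\le Js|A\cap P|$. By \eqref{dec1},
$$ N_s(A)\le L_s^rJs|A|\le s^{C(r+1)}|A|,$$
which is the assertion of the theorem.

To see that the exponent is optimal, take $Y=k=s$ in \eqref{example}. The set $A$ lies in a group of rank $d-1$, and for large $s$ and $d$,
$$ E_s(A)\ge\frac{|A|^{2s}}{|sA|}\ge s^{sd/2}|A|^s.$$

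\subsection{Proof of Lemma \ref{sidon}}

For $x\in S$ put $\phi_x(\sigma)=\sigma x/|\sigma x|$, and let $\rho=1-1/t$. If $|w|=1$, then $|1-\rho w|^2=t^{-2}+\rho|1-w|^2$. So for $\Delta\ge0$,
$$ |1-e^{-\Delta}w|\le|1-w|+\Delta\le(1+1/t+t\Delta)\,|1-\rho w|.$$
Take $\Delta=|\lambda_x(\sigma)-\lambda_y(\sigma)|$, and factor the larger of $|\sigma x|$ and $|\sigma y|$ out of $|\sigma x-\sigma y|$. This gives, at every $\sigma$,
$$ \log|\sigma x-\sigma y|\le\log|1-\rho\phi_x\overline{\phi_y}|+\frac1t+(t+1)(|\lambda_x|+|\lambda_y|).$$
By \eqref{norm}, it follows that $\E\log|1-\rho\phi_x\overline{\phi_y}|\ge-4/t$ whenever $x\ne y$.

Let $T\subset S$ have $t$ elements. Expanding the logarithm, we get
$$ \rho\Big\|\sum_{x\in T}\phi_x\Big\|^2\le\sum_{j\ge1}\frac{\rho^j}{j}\Big\|\sum_{x\in T}\phi_x^j\Big\|^2=-\sum_{x,y\in T}\E\log|1-\rho\phi_x\overline{\phi_y}|\le t\log t+4t.$$
By the choice of $t$, this implies $\|\sum_{x\in T}\phi_x\|<t/(8s)$.

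Join distinct $x,y\in S$ by an edge if $|\operatorname{Re}\langle\phi_x,\phi_y\rangle|\ge1/(8s)$. If a vertex had $2t$ neighbours, then $t$ of them would give real parts of the same sign, contradicting the last bound. Hence the graph can be properly coloured with $2t$ colours.

Let $S'$ be a colour class. Suppose that $\sum_{x\in S'}n_xx=0$, where the $n_x$ are integers and $n=\sum|n_x|$ satisfies $1\le n\le2s$. Since $S'$ contains no edge,
$$ \Big\|\sum n_x\phi_x\Big\|^2\ge n-\frac{n^2}{8s}\ge\frac34.$$
On the other hand, by Markov's inequality, all but a proportion $20s^2\delta$ of the embeddings satisfy $|\lambda_x(\sigma)|\le1/(10s)$ for every $x$ with $n_x\ne0$. For these embeddings $|\sigma x-\phi_x(\sigma)|\le1/(8s)$, and so $|\sum n_x\phi_x(\sigma)|\le1/4$. For the others this sum is at most $2s$ in modulus. Thus
$$ \Big\|\sum n_x\phi_x\Big\|^2\le\frac1{16}+80s^4\delta<\frac34,$$
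a contradiction. So in every solution counted by $E_s(S')$, the $y_i$ are a rearrangement of the $x_i$. Hence $E_s(S')\le s!\,|S'|^s$, which proves the lemma.

\section{Proof of Theorem \ref{rank}}

We follow the strategy of Green, Manners and Tao \cite{GMT}, who pass from a lattice to its reduction modulo $2$. The sharp constant comes from a weighted extremal choice of subsets, together with a count of binary expansions.

We may assume that the ambient group is generated by $A$. We may also divide by its torsion subgroup, since this does not increase $|kA|$, and taking preimages preserves rank. So we work in $\Z^D$.

The product of the ratios $|2^{i+1}A|/|2^iA|$ over $0\le i<\lfloor\epsilon\log_2k\rfloor$ is at most $k^r$. Hence there is $j\le k^\epsilon/2$ such that $B=jA$ satisfies
$$ |B+B|\le K|B|,\qquad K=e^{2r/\epsilon}.$$

Choose non-empty sets $B_1,B_2\subset B$ that maximize
$$ \Phi(B_1,B_2)=\frac\epsilon2\log(|B_1||B_2|)-d[U_1;U_2],$$
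where $U_1$ and $U_2$ are independent and uniform on $B_1$ and $B_2$. Since $\Phi(B,B)\ge\epsilon\log|B|-\log K$, the larger of the two sets, say $B_1$, has at least $K^{-1/\epsilon}|B|$ elements.

Let $\Lambda$ be the group generated by $B_1-B_1$ and $B_2-B_2$. Elements of $A$ in distinct cosets of $\Lambda$ give disjoint translates of $B_1$ inside $A+B$. The number of cosets that meet $A$ is therefore at most
$$ \frac{|B+B|}{|B_1|}\le K^{1+1/\epsilon}\le\exp(4r/\epsilon^2).$$
It remains to bound the rank of $\Lambda$.

Fix $b_i\in B_i$ and put $X_i=U_i-b_i$, so that $X_i$ takes values in $\Lambda$. For a homomorphism $\pi$ defined on $\Lambda$, write
$$ h(\pi)=\tfrac12\Ent(\pi X_1)+\tfrac12\Ent(\pi X_2).$$
The chain rule and the fact that conditioning reduces entropy give
$$ \Ent(X_1+X_2)\ge\Ent(\pi X_1+\pi X_2)+\Ent(X_1+X_2\mid\pi X_1,\pi X_2).$$
Given $\pi X_1$ and $\pi X_2$, the variables $U_1$ and $U_2$ are independent and uniform on subsets $B_1'$ and $B_2'$ of $B$. It follows that $\Phi(B_1,B_2)$ is at most $\epsilon h(\pi)-d[\pi X_1;\pi X_2]$ plus the average of $\Phi(B_1',B_2')$. By maximality,
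\begin{equation}\label{quotient}
d[\pi X_1;\pi X_2]\le\epsilon h(\pi)\qquad\text{for every }\pi.
\end{equation}

Suppose that $\pi$ maps $\Lambda$ onto a vector space $W$ over $\F_2$. Apply Theorem \ref{pfr} to $Y_i=\pi X_i$ to obtain a subspace $V$, and let $\pi':\Lambda\to W/V$ be the induced map. We have
$$ 2d[Y_i;U_V]=2\Ent(\pi'X_i)+\log|V|-\Ent(Y_i).$$
The right side is at least $\log|V|-\Ent(Y_i)$. It is also at least $\Ent(\pi'X_i)$, because $\Ent(Y_i)\le\Ent(\pi'X_i)+\log|V|$. Averaging over $i$ and using \eqref{quotient}, we find that
$$ \log|V|\le(1+11\epsilon)h(\pi),\qquad h(\pi')\le11\epsilon\,h(\pi).$$

Iterate this step, starting from the reduction map $\pi_0:\Lambda\to\Lambda/2\Lambda$. The successive quotients are finite and decreasing, so they eventually stabilize, and at that point $h=0$. The variables $X_i$ take the value $0$ with positive probability, and their supports generate $\Lambda$. So the final quotient is trivial. Summing the geometric series gives
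\begin{equation}\label{rankbound}
\operatorname{rank}(\Lambda)\log2=\log|\Lambda/2\Lambda|\le\frac{1+11\epsilon}{1-11\epsilon}\,h(\pi_0).
\end{equation}

Finally, fix $i$, and let $T\subset B_i-b_i$ contain one representative of each class modulo $2\Lambda$ that meets $B_i-b_i$. Put $n=\lfloor\log_2(k/j)\rfloor\ge(1-\epsilon)\log_2k$. Since $\Lambda$ is torsion-free, the $|T|^n$ sums
$$ t_0+2t_1+\dots+2^{n-1}t_{n-1},\qquad t_0,\dots,t_{n-1}\in T,$$
are distinct. They lie in a translate of $(2^n-1)jA$, which has at most $|kA|\le k^r$ elements. Therefore
$$ \Ent(\pi_0X_i)\le\log|T|\le\frac{r\log2}{1-\epsilon}.$$
Substituting into \eqref{rankbound}, we conclude that
$$ \operatorname{rank}(\Lambda)\le\frac{1+11\epsilon}{(1-11\epsilon)(1-\epsilon)}\,r\le(1+30\epsilon)r.$$
Theorem \ref{rank} is proved.

\section{Proof of Theorem \ref{decoupling}}

Regard the additive group generated by $S$ as discrete, and give its compact dual group the Haar probability measure. For $T\subset S$ put $f_T(\chi)=\sum_{x\in T}\chi(x)$. By orthogonality,
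\begin{equation}\label{lp}
N_s(T)=\|f_T\|_{2s}^2.
\end{equation}
The key step is the following form of the smoothness inequality for $L^p$, which also underlies Rio's martingale inequality \cite{Ri}.

\begin{lemma}\label{smooth}
Let $T$ and $T'$ be disjoint non-empty subsets of $S$. Suppose that no element of $T'$ has the form $x_1+\dots+x_s-y_1-\dots-y_{s-1}$ with all $x_i,y_i\in T$. Then
$$ N_s(T\cup T')\le N_s(T)+(2s-1)N_s(T').$$
\end{lemma}

Consider first a single absolute value, and let $S_e$ be the set of elements of $S$ of level $e$. In the non-archimedean case, add these sets one at a time in increasing order of level. The ultrametric inequality shows that Lemma \ref{smooth} applies at every step, so $N_s(S)\le2s\sum_eN_s(S_e)$.

In the archimedean case, put $\nu=\lceil\log2s\rceil+1$, and split $S$ into $\nu$ parts according to the level modulo $\nu$. Within one part, an element of level $e$ has absolute value at least $\exp(e)$. A signed sum of $2s-1$ elements of lower level has absolute value less than $2s\exp(e-\nu+1)\le\exp(e)$. So the same argument applies to each part. Recombining the parts by the triangle and Cauchy--Schwarz inequalities costs a factor $\nu$, and $2s\nu\le L_s$.

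In both cases $N_s(S)\le L_s\sum_eN_s(S_e)$. Applying this for each of the $n$ absolute values in turn proves \eqref{dec1}.

If every class contains at most $M$ elements of $S$, then the trivial bound $N_s(S\cap P)\le|S\cap P|^2$ gives $N_s(S)\le L_s^nM|S|$. By the Cauchy--Schwarz inequality, $|S|^2\le|sS|^{1/s}N_s(S)$. Together these give \eqref{dec2}.

\subsection{Proof of Lemma \ref{smooth}}

Write $g=f_T$ and $f=f_{T'}$, and for real $t$ let
$$ \psi(t)=\int|g+tf|^{2s}.$$
This is a positive polynomial in $t$. By the hypothesis and orthogonality,
$$ \psi'(0)=2s\operatorname{Re}\int g^s\,\overline g^{\,s-1}\,\overline f=0.$$
Differentiating twice and using H\"older's inequality, we obtain
$$ \psi''(t)\le2s(2s-1)\int|g+tf|^{2s-2}|f|^2\le2s(2s-1)\,\psi(t)^{1-1/s}\,\|f\|_{2s}^2.$$
Therefore
$$ (\psi^{1/s})''\le\frac1s\,\psi^{1/s-1}\psi''\le2(2s-1)\|f\|_{2s}^2.$$
Taylor's formula on $[0,1]$ now gives $\psi(1)^{1/s}\le\psi(0)^{1/s}+(2s-1)\|f\|_{2s}^2$. In view of \eqref{lp}, this is the assertion of the lemma.

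\begin{thebibliography}{99}

\bibitem{AV} F. Amoroso and E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. \textbf{150} (2009).

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781 (2026).

\bibitem{BC04} J. Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem{BC09} J. Bourgain and M.-C. Chang, \emph{Sum-product theorems in algebraic number fields}, J. Anal. Math. \textbf{109} (2009).

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem{Ch} M.-C. Chang, \emph{The Erd\H os--Szemer\'edi problem on sum set and product set}, Ann. of Math. \textbf{157} (2003).

\bibitem{Du} R. M. Dudley, \emph{Central limit theorems for empirical measures}, Ann. Probab. \textbf{6} (1978).

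\bibitem{DR} A. Dvoretzky and C. A. Rogers, \emph{Absolute and unconditional convergence in normed linear spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{36} (1950).

\bibitem{ES} P. Erd\H os and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025).

\bibitem{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem{HIS} D. Hart, A. Iosevich and J. Solymosi, \emph{Sum-product estimates in finite fields via Kloosterman sums}, Int. Math. Res. Not. (2007).

\bibitem{Ma} J. Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. \textbf{44} (1978).

\bibitem{MRSZ} D. Matolcsi, I. Z. Ruzsa, G. Shakan and D. Zhelezov, \emph{An analytic approach to cardinalities of sumsets}, Combinatorica \textbf{42} (2022).

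\bibitem{Mu} A. Mudgal, \emph{An Elekes--R\'onyai theorem for sets with few products}, Int. Math. Res. Not. (2024).

\bibitem{PZ} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. \textbf{392} (2021).

\bibitem{Ri} E. Rio, \emph{Moment inequalities for sums of dependent random variables under projective conditions}, J. Theoret. Probab. \textbf{22} (2009).

\bibitem{Se} J.-P. Serre, \emph{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris \textbf{296} (1983).

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
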